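\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{expl}[thm]{Example}
\newtheorem{rem}[thm]{\it Remark}

\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\hX}{\hat{X}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title[Fano varieties of Picard number one with large degree]{Fano varieties of Picard number one with large degree in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


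\begin{abstract}
We construct, in every odd characteristic, smooth Fano varieties of Picard number one whose anti-canonical degree is larger than that of the projective space of the same dimension. In dimension $n$ we reach degree at least $n^{(5/3-o(1))n}$, so that no bound of the form $(Cn)^n$ holds.
\end{abstract}

\maketitle

\section{Introduction}

By several measures of positivity, the anti-canonical divisor of $\bP^n$ is the largest possible. Among complex Fano manifolds of dimension $n$, the projective space has the largest index by Kobayashi and Ochiai \cite{ko73}, and the largest minimal degree of a curve by Cho, Miyaoka and Shepherd-Barron \cite{cmsb}. It also has the largest Seshadri constant. This is due to Bauer and Szemberg \cite{bs09} in the smooth case, to Liu and Zhuang \cite{lz18} for $\bQ$-Fano varieties, and to Zhuang \cite{zhu22} in positive characteristic.

For the \emph{degree} $((-K_X)^n)$ the picture is less clear. Debarre \cite{deb99} found Fano manifolds of Picard number two and degree at least $n^{(2-o(1))n}$. For Picard number one, a long-standing conjecture predicts that
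\begin{equation}\label{conj}
((-K_X)^n)\le ((-K_{\bP^n})^n)=(n+1)^n.
\end{equation}
Over $\bC$, the work of Nadel \cite{nad91}, Campana \cite{cam91} and Koll\'ar, Miyaoka and Mori \cite{kmm92} gives the weaker bound $(n(n+1))^n$. The inequality \eqref{conj} was proved by Hwang \cite{hwa03} for $n=4$, by Fujita \cite{fuj18} for K-semistable $X$, and recently by Lyu and Zhang \cite{lyz26} whenever $T_X$ is semistable. Semistability can fail in Picard number one, as Kanemitsu \cite{kan21} showed. For $n\le3$ the inequality follows from the classification, which is now available in all characteristics (see \cite{tan26}). To our knowledge, no smooth Fano variety of Picard number one violating \eqref{conj} has been found over any algebraically closed field.

Our main result says that \eqref{conj} fails in every odd characteristic, and that it does not even predict the correct order of growth. Throughout the paper, $k$ is an algebraically closed field of characteristic $p\ge3$.

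\begin{thm}\label{mainthm}
For every $n\ge 500$ there is a smooth Fano variety $V$ over $k$ of dimension $n$ and Picard number one such that
\[
((-K_V)^n)\ \ge\ \left(\frac{n}{2p\log n}\right)^{5n/3}.
\]
In particular, for any constant $C$ and all sufficiently large $n$, there is such a variety with $((-K_V)^n)>(Cn)^n$.
\end{thm}

By \cite{zhu22}, the Seshadri constants of $-K_V$ are at most $n$ whenever $V\not\cong\bP^n$. So in odd characteristic $\bP^n$ is extremal for the local positivity of the anti-canonical divisor, but it is far from extremal for the degree, even in Picard number one. We stress that our examples do not settle \eqref{conj} over $\bC$, which is the usual setting of the conjecture, or in characteristic two (see Remark \ref{rem:lift}).

Theorem \ref{mainthm} follows from a more precise statement. For integers $N\ge3$ and $q\ge1$, put
\begin{equation}\label{eq:d}
d(N,q):=\sum_{j=0}^{N-2}\frac{N-1-j}{N-1+j}\binom{N-1+j}{j}q^{N-2-j}\ \ge\ q^{N-2}.
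\end{equation}

\begin{thm}\label{thm:smooth}
Let $q>1$ be a power of $p$, and let $N$ and $c\ge1$ be integers such that $r:=N+2-q-2c$ is positive. Then there is a smooth projective variety $V$ over $k$ of dimension $n=2N-2-c$ and Picard number one, with an ample Cartier divisor $H$, such that
\[
-K_V\sim_{\bQ}rH\qquad\text{and}\qquad (H^n)=2^c\,d(N,q).
\]
\end{thm}

For instance, \eqref{conj} fails in dimension $41$ when $p=7$ (Example \ref{ex:41}). In every odd characteristic it fails for varieties with $r=\frac n2-O(1)$ (Example \ref{ex:index}). The varieties $V$ are complete intersections in the following mildly singular ones.

\begin{thm}\label{thm:key}
Let $q>1$ be a power of $p$ and let $N\ge3$. Then there is a normal projective variety $X$ over $k$ of dimension $2N-2$, with an ample Cartier divisor $H$, such that:
\begin{enumerate}
\item $X$ is the image of a weighted Grassmannian under a finite universal homeomorphism of degree $q$;
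\item $X$ is smooth outside a finite set;
\item $-K_X\sim_{\bQ}(N+2-q)H$ and $(H^{2N-2})=d(N,q)$.
\end{enumerate}
\end{thm}

Purely inseparable quotients are a classical source of examples (see \cite{eke87}). Waldron and Witaszek \cite{ww26} recently used one to construct a smooth Fano fourfold without free rational curves in characteristic two. The difficulty here is to keep the Picard number equal to one and the degree large while removing the singularities.

\medskip

We now outline the paper. Section \ref{sec2} contains the proof of Theorem \ref{thm:key}. We start from a weighted form $G$ of $\Gr(2,N+1)$ in the sense of Corti and Reid \cite{cr02}, whose points may be viewed as a position $x$ together with a velocity $v$. It has very large degree, and it has transversal singularities of type $\frac1q(1,1)$ along a copy of $\Gr(2,N)$. In characteristic $p$ such a singularity maps onto a smooth germ with degree only $q$. The obvious global version of this map is the quotient by the infinitesimal free motion $x\mapsto x+tv$ with $t^q=0$. However, this motion fixes a copy of $\bP^{N-1}$, which is too large for a Fano complete intersection to avoid. We therefore use the equation of motion $\ddot x_i=-x_i^{2q}/x_i^{3}$ instead. As $x_i^{2q}$ behaves like a constant, this is the classical inverse cube force, whose solutions are square roots of quadratic polynomials (see \cite{pin50}). The new quotient is still smooth along $\Gr(2,N)$, and only finitely many fixed points remain (Lemma \ref{lem:free}).

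In Section \ref{sec3} we verify Bertini's theorem for a linear subsystem of $|2H|$ and deduce Theorem \ref{thm:smooth}. In Section \ref{sec4} we choose the parameters, prove Theorem \ref{mainthm} and give examples.

\section{Proof of Theorem \ref{thm:key}}\label{sec2}

Fix a power $q>1$ of $p$ and an integer $N\ge3$. All points are closed points. For a $k$-algebra $A$, we write $A^q$ for the subring of $q$-th powers. The indices $i,j$ run from $1$ to $N$ unless we say otherwise.

\subsection{The weighted Grassmannian}

Grade $k[x,v]=k[x_1,\dots,x_N,v_1,\dots,v_N]$ by $\deg x_i=1$ and $\deg v_i=q-1$. Put
\[
w_{ij}:=x_iv_j-x_jv_i,\qquad R:=k[x_i,w_{ij}]\subset k[x,v],
\]
so that $\deg w_{ij}=q$. Let $C:=\Spec R$ and $G:=\Proj R$. If we set $(x_0,v_0):=(0,1)$, then $w_{i0}=x_i$. Thus $C$ is the affine cone over $\Gr(2,N+1)$. It is normal of dimension $2N-1$ and smooth away from its vertex $0$. We have the standard charts
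\begin{equation}\label{eq:charts}
\begin{aligned}
R[x_1^{-1}]&=k[x_1^{\pm1},x_2,\dots,x_N,w_{12},\dots,w_{1N}],\\
R[w_{12}^{-1}]&=k[w_{12}^{\pm1},x_1,x_2,w_{13},\dots,w_{1N},w_{23},\dots,w_{2N}].
\end{aligned}
\end{equation}
Over the open set $(x\ne0)\subset C$, the map $\bA^{2N}\to C$ is surjective, and its fibers are the lines $\{(x,v+ax)\mid a\in k\}$.

\begin{lem}\label{lem:G}
The following hold.
\begin{enumerate}
\item $\cO_G(q)$ is an ample line bundle with top self-intersection $q\,d(N,q)$.
\item $C\setminus0$ carries a nowhere vanishing top form which is homogeneous of degree $q(N-1)+2$.
\item $G$ is covered by open sets which are images of $\bA^{2N-2}$ under finite universal homeomorphisms, and $\dim H^2(G,\bQ_\ell)=1$ for $\ell\ne p$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The $q$-th Veronese subring of $R$ is generated by $R_q$, so $\cO_G(q)$ is a very ample line bundle. On $\bP^{N-1}$ consider the bundle $\cE=\cO(q)\oplus\Omega^1(2)$. It is generated by the monomials of degree $q$ in $x$ and the forms $x_idx_j-x_jdx_i$. We let these correspond to the same monomials and to the $w_{ij}$ in $R_q$. By the first chart in \eqref{eq:charts}, they define a birational morphism $\bP(\cE)\to G$ under which $\cO_G(q)$ pulls back to $\cO_{\bP(\cE)}(1)$. So the top self-intersection is the coefficient of $h^{N-1}$ in
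\[
\frac1{c(\cE^\vee)}=\frac{1-2h}{(1-qh)(1-h)^N}.
\]
The coefficient of $h^j$ in $(1-2h)/(1-h)^N$ is $\frac{N-1-j}{N-1+j}\binom{N-1+j}{j}$, which gives (1).

(2) The canonical bundle of $\Gr(2,N+1)$ is $\cO(-N-1)$. Hence $C\setminus0$ has a nowhere vanishing top form of degree $N+1$ for the Pl\"ucker grading. On the first chart it must be a constant multiple of
\[
x_1^{2-N}\,dx_1\wedge\dots\wedge dx_N\wedge dw_{12}\wedge\dots\wedge dw_{1N}.
\]
For our grading this form has degree $q(N-1)+2$.

(3) By \eqref{eq:charts}, the open set $(x_1\ne0)$ of $G$ is $\bA^{2N-2}$, and the open set $(w_{12}\ne0)$ is isomorphic to $\bA^{2N-4}\times\Spec k[x_1^q,x_1^{q-1}x_2,\dots,x_2^q]$. This proves the first assertion. The closed set $(x=0)$ of $G$ is $\Gr(2,N)$. Its complement is an $\bA^{N-1}$-bundle over $\bP^{N-1}$, whose compactly supported cohomology vanishes in degrees less than $2N-2$. As $2N-2\ge4$, we get $H^2(G,\bQ_\ell)\cong H^2(\Gr(2,N),\bQ_\ell)$.
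\end{proof}

\subsection{The quotient}

Let $E$ be the three-dimensional space of binary quadratic forms in variables $\lambda,t$. It carries the nondegenerate $\mathrm{SL}_2$-invariant pairing
\[
\langle a\lambda^2+2b\lambda t+ct^2,\ a'\lambda^2+2b'\lambda t+c't^2\rangle=ac'+a'c-2bb'.
\]
Define
\begin{align*}
Q_i&:=(\lambda x_i+tv_i)^2-t^2x_i^{2q-2},\\
I_{ij}&:=\langle Q_i,Q_j\rangle=w_{ij}^2-x_i^2x_j^{2q-2}-x_i^{2q-2}x_j^2\ \in R_{2q}.
\end{align*}
Note that $I_{ii}=-2x_i^{2q}$. Let $L$ be the fraction field of $R$, and put
\[
L':=L^q(I_{ij}\mid 1\le i,j\le N),\qquad S:=R\cap L',\qquad \hX:=\Spec S.
\]
The ring $S$ is normal. Since $R^q\subset S\subset R$, it is finitely generated, and $\pi:C\to\hX$ is a finite universal homeomorphism. We use $\pi$ to identify the points of $C$ and $\hX$.

The field $L'$ is stable under the $k^*$-action, so $S$ is a graded subring of $R$. Moreover, $L'$ is the fraction field of the graded ring $R^q[I_{ij}]$, so all degrees occurring in $S$ are divisible by $q$. We define
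\[
X:=\Proj S,\qquad H:=\cO_X(q).
\]
Near each point of $\hX\setminus0$ there is an invertible homogeneous function of degree exactly $q$. Indeed, if $x_i\ne0$ we take $x_i^q$. If $x=0$ at the point, then $I_{ij}=w_{ij}^2\neq0$ there for some $i,j$, and we take $w_{ij}^q/I_{ij}^{(q-1)/2}$. Therefore $H$ is an ample line bundle, its pullback to $G$ is $\cO_G(q)$, and $\hX\setminus0\to X$ is the $\bG_m$-torsor associated with $H$.

The next lemma is used both to bound $[L:L']$ and to prove Bertini's theorem.

\begin{lem}\label{lem:rank}
Let $(x,v)\in\bA^{2N}$. Put $J=\{i\mid(x_i,v_i)\ne(0,0)\}$ and $m=|J|$, and let $e$ be the dimension of the span of $Q_1,\dots,Q_N$ in $E$. Then the differentials $dI_{ij}$ at $(x,v)$ span a space of dimension at least $(e-1)m-\binom e2$.
\end{lem}

\begin{proof}
For $i\in J$, the map $(x_i,v_i)\mapsto Q_i$ has coordinates $x_i^2$, $x_iv_i$ and $v_i^2-x_i^{2q-2}$. Considering the cases $x_i\ne0$ and $x_i=0\ne v_i$, we see that $Q_i\ne0$ and that the differential of this map is injective. The function $\langle Q_i,Q_i\rangle=-2x_i^{2q}$ has zero differential, so the image of the differential is exactly the plane $Q_i^\perp$.

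Now consider the linear map
\[
E^J\ni(P_i)_{i\in J}\longmapsto\big(\langle P_i,Q_j\rangle+\langle Q_i,P_j\rangle\big)_{i,j\in J}.
\]
Since the pairing is nondegenerate, its image consists of the symmetric bilinear forms on $k^J$ whose restriction to the kernel of $(Q_i):k^J\to E$ is zero. So its rank is $em-\binom e2$. The differential of $(I_{ij})_{i,j\in J}$ is its restriction to $\prod_{i\in J}Q_i^\perp$, which has codimension $m$ in $E^J$. The lemma follows.
\end{proof}

The three coordinates of $Q_i$ are linearly independent polynomials, so $m=N$ and $e=3$ at a general point. By Lemma \ref{lem:rank}, some $2N-3$ of the $I_{ij}$ have linearly independent differentials in $\Omega_{L/k}$. Adding two elements of $L$ to them, we get a $p$-basis of $L$, and a $p$-basis generates $L$ over $L^q$. Hence
\begin{equation}\label{eq:upper}
[L:L']\le q^2.
\end{equation}

\subsection{The infinitesimal motion}

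Let $M=k(x,v)$, and put
\[
\cA:=M[\mu,t]/(\mu^q,t^q),\qquad \fn:=(\mu,t),\qquad\lambda:=1+\mu.
\]
For $0\le i\le N$ let $s_i:=\mu x_i+tv_i\in\fn$. In particular, $s_0=t$. We also put
\[
\delta_{ij}:=x_i^{2q-3}x_j-x_ix_j^{2q-3}.
\]

\begin{lem}\label{lem:theta}
There is a $k$-algebra homomorphism $\Theta:M\to\cA$ with $\Theta(f)\equiv f\pmod{\fn}$ for all $f\in M$, such that:
\begin{enumerate}
\item $\Theta(f)=f$ for all $f\in L'$;
\item $\Theta(R)\subset R[s_0,s_1,\dots,s_N]$;
\item $\Theta(x_i)\equiv x_i+s_i$ and $\Theta(w_{ij})\equiv w_{ij}+\delta_{ij}s_0\pmod{\fn^2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $p\mid q$, the $M$-linear derivations $\partial_\lambda=\partial_\mu$ and $\partial_t$ are well defined on $\cA$. Since $p$ is odd, $Q_i(\lambda,t)\in\cA$ has a unique square root $\xi_i$ with $\xi_i\equiv x_i\pmod\fn$. Define
\[
\Theta(x_i):=\xi_i,\qquad\Theta(v_i):=\lambda^{-1}\partial_t\xi_i.
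\]
This homomorphism $k[x,v]\to\cA$ is the identity modulo $\fn$, so it extends to $M$.

(1) Elements of $\fn$ have zero $q$-th power, so $\Theta$ fixes $M^q$. Consider the following two quadratic forms in variables $a,b$ with coefficients in $\cA$:
\[
\big(a\Theta(x_i)+b\Theta(v_i)\big)^2-b^2\Theta(x_i)^{2q-2}\qquad\text{and}\qquad Q_i(a\lambda,\ at+b\lambda^{-1}).
\]
In both, the coefficient of $a^2$ is the unit $\xi_i^2$, and the coefficient of $ab$ is $\lambda^{-1}\partial_t(\xi_i^2)$. Both have self-pairing $-2x_i^{2q}$. For the first form this holds because $\Theta(x_i)^q=x_i^q$, and for the second because the substitution has determinant one. So the two forms are equal. In other words, applying $\Theta$ to the coefficients transforms all the $Q_i$ by the same element of $\mathrm{SL}_2(\cA)$. Hence $\Theta(I_{ij})=I_{ij}$, which proves (1).

(2) and (3). Put $u_i:=\lambda x_i+tv_i=x_i+s_i$, so that $u_i^q=x_i^q$. We expand $\xi_i=u_i(1-t^2x_i^{2q-2}u_i^{-2})^{1/2}$ by the binomial series, whose coefficients lie in $\bZ[\frac12]$. This gives $\xi_i=\Phi(x_i,u_i,t)$, where
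\[
\Phi(y,u,t):=u+\sum_{l=1}^{(q-1)/2}(-1)^l\binom{1/2}{l}t^{2l}\,y^{(2q-2)l-q}\,u^{q+1-2l}.
\]
All exponents here are positive, so $\Phi$ is a polynomial. This proves the assertions on $\Theta(x_i)$.

Euler's identity for $Q_i$ implies $\xi_i=\lambda\partial_\lambda\xi_i+t\partial_t\xi_i$. Therefore
\[
\Theta(w_{ij})=\lambda^{-1}(\xi_i\partial_t\xi_j-\xi_j\partial_t\xi_i)=\partial_\lambda\xi_i\,\partial_t\xi_j-\partial_t\xi_i\,\partial_\lambda\xi_j.
\]
Let $\alpha_i$ and $\beta_i$ be the values of $\partial\Phi/\partial u$ and $\partial\Phi/\partial t$ at $(x_i,u_i,t)$. They lie in $k[x_i,s_i,s_0]$, and we have $\partial_\lambda\xi_i=\alpha_ix_i$ and $\partial_t\xi_i=\alpha_iv_i+\beta_i$. Hence
\[
\Theta(w_{ij})=\alpha_i\alpha_jw_{ij}+\alpha_i\beta_jx_i-\alpha_j\beta_ix_j\ \in R[s_0,\dots,s_N].
\]
Finally, $\alpha_i\equiv1$ and $\beta_i\equiv-t\,x_i^{2q-3}\pmod{\fn^2}$, which gives the congruence for $\Theta(w_{ij})$.
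\end{proof}

Let $B\subset C$ be the closed set where $w_{ij}=\delta_{ij}=0$ for all $1\le i,j\le N$. At a point of $B$, the ratios of the nonzero coordinates $x_i$ are $(2q-4)$-th roots of unity. So $B$ is the cone over a finite subset of $X$. Let $X^\circ$ be the complement of this finite set, and put $C^\circ=C\setminus B$ and $\hX^\circ=\hX\setminus B$.

\begin{lem}\label{lem:free}
Let $1\le i\ne j\le N$, and let $(f,g_1,g_2)$ be either $(w_{ij},x_i,x_j)$ or $(\delta_{ij},x_i,w_{ij})$. Then $R_f:=R[f^{-1}]$ is a free module over $S_f:=S[f^{-q}]$ with basis $g_1^ag_2^b$, where $0\le a,b<q$. Consequently $[L:L']=q^2$, and $\hX^\circ$ and $X^\circ$ are smooth.
\end{lem}

\begin{proof}
Let $(T_1,T_2)=(s_i,s_j)$ in the first case and $(T_1,T_2)=(s_i,s_0)$ in the second. These are independent linear forms in $\mu,t$, so the monomials $T_1^aT_2^b$ with $0\le a,b<q$ form an $M$-basis of $\cA$. They also form an $R_f$-basis of the subring $\cA_f:=R_f[T_1,T_2]$.

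We have the relations
\[
w_{ab}s_c+w_{bc}s_a+w_{ca}s_b=0\qquad(0\le a,b,c\le N).
\]
In the first case $w_{ij}$ is invertible in $R_f$. In the second case $w_{i0}=x_i$ is invertible, as it divides $\delta_{ij}$. So in both cases $s_0,\dots,s_N$ lie in $\cA_f$. By Lemma \ref{lem:theta}(2) and the equality $\Theta(f^q)=f^q$, we get $\Theta(R_f)\subset\cA_f$.

By Lemma \ref{lem:theta}(3), modulo $(T_1,T_2)^2$ the elements $\Theta(g_1)-g_1$ and $\Theta(g_2)-g_2$ are equal to $T_1$ and $T_2$ times units of $R_f$. Since the ideal $(T_1,T_2)$ is nilpotent, $\Theta(g_1)$ and $\Theta(g_2)$ generate the $R_f$-algebra $\cA_f$. Their $q$-th powers lie in $R_f$. Thus the $q^2$ elements $\Theta(g_1^ag_2^b)$ span the free module $\cA_f$ of rank $q^2$. They are therefore an $R_f$-basis of $\cA_f$, and an $M$-basis of $\cA$.

The map $\Theta$ is $L'$-linear by Lemma \ref{lem:theta}(1). So the monomials $g_1^ag_2^b$ are linearly independent over $L'$, and by \eqref{eq:upper} they form a basis of $L$ over $L'$. Given $h\in R_f$, write $h=\sum c_{ab}g_1^ag_2^b$ with $c_{ab}\in L'$. Then
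\[
\sum c_{ab}\,\Theta(g_1^ag_2^b)=\Theta(h)\in\cA_f,
\]
so that $c_{ab}\in R_f\cap L'=S_f$. This proves the freeness.

The ring $R_f$ is regular and faithfully flat over $S_f$, so $S_f$ is regular. The open sets $\Spec S_f$ cover $\hX^\circ$. Hence $\hX^\circ$ is smooth, and so is the base $X^\circ$ of the $\bG_m$-torsor $\hX^\circ\to X^\circ$.
\end{proof}

The next computation is a version of the usual canonical bundle formula for the quotient by a foliation (cf.\ \cite{eke87}).

\begin{lem}\label{lem:K}
In the notation of Lemma \ref{lem:free}, the differentials $d(g_1^q)$ and $d(g_2^q)$ are linearly independent at every point of $\Spec S_f$. Moreover, $-qK_X\sim q(N+2-q)H$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:free} we have $R_f\cong S_f[Y_1,Y_2]/(Y_1^q-g_1^q,\,Y_2^q-g_2^q)$. Hence
\[
\Omega_{R_f}\cong\frac{R_f\otimes_{S_f}\Omega_{S_f}}{\big(d(g_1^q),\,d(g_2^q)\big)}\oplus R_f\,dg_1\oplus R_f\,dg_2.
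\]
Both $\Omega_{R_f}$ and $\Omega_{S_f}$ are locally free of rank $2N-1$, so the first assertion follows. Let $F$ be the $q$-th power Frobenius of $C$. The map $g\mapsto 1\otimes d(g^q)$ from $R$ to $R\otimes_S\Omega_S$ is an $F$-linear derivation which vanishes on $S$. It induces the first map in the following sequence of graded vector bundles on $C^\circ$, which is exact by the above description:
\begin{equation}\label{eq:seq}
0\to F^*\Omega_{C/\hX}\to\pi^*\Omega_{\hX}\to\Omega_C\to\Omega_{C/\hX}\to0.
\end{equation}
Taking determinants, we get $\pi^*\omega_{\hX}\cong\omega_C\otimes(\det\Omega_{C/\hX})^{\otimes(q-1)}$ on $C^\circ$.

The map $h\mapsto\Theta(h)-h$ is an $L'$-derivation $L\to\fn/\fn^2$ which sends $x_i$ to $s_i$. It induces an isomorphism $M\otimes_L\Omega_{L/L'}\cong\fn/\fn^2$. Since $s_i\wedge s_j=w_{ij}\,\mu\wedge t$, the rational section
\[
\eta:=\frac{dx_i\wedge dx_j}{w_{ij}}
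\]
of $\det\Omega_{C/\hX}$ does not depend on $i\ne j$. By Lemma \ref{lem:free} it is a generator wherever some $w_{ij}$ is nonzero. The remaining locus has codimension $N-1\ge2$, so $\eta$ is a generator on all of $C^\circ$. Its degree is $2-q$.

By Lemma \ref{lem:G}(2), $\pi^*\omega_{\hX}$ thus has a nowhere vanishing section on $C^\circ$ of degree
\[
q(N-1)+2+(q-1)(2-q)=q(N+2-q).
\]
As $R^q\subset S$, its $q$-th power descends to a nowhere vanishing section of $\omega_{\hX}^{\otimes q}$ on $\hX^\circ$, of degree $q^2(N+2-q)$. Now $\hX^\circ\to X^\circ$ is the $\bG_m$-torsor associated with $H=\cO_X(q)$, and $\omega_{\hX^\circ}$ is equivariantly the pullback of $\omega_{X^\circ}$. So this section trivializes $qK_X+q(N+2-q)H$ on $X^\circ$. Since $X\setminus X^\circ$ is finite, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
We have $L=k(G)(x_1)$ and $L'=k(X)(x_1^q)$, where $x_1$ is transcendental over $k(G)$. Since $[L:L']=q^2$, the finite universal homeomorphism $G\to X$ has degree $q$. Lemma \ref{lem:G}(1) then gives $(H^{2N-2})=d(N,q)$. The other assertions are contained in Lemmas \ref{lem:free} and \ref{lem:K}.
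\end{proof}

\section{Smooth complete intersections}\label{sec3}

This section is devoted to Theorem \ref{thm:smooth}, and we keep the notation of Section \ref{sec2}. Hypersurfaces of large degree would destroy the Fano condition. So we work with the subspace
\[
\Lambda:=\mathrm{span}\{x_i^qx_j^q,\ I_{ij}\}\subset S_{2q}\subset H^0(X,2H).
\]
It is base point free, because $I_{ij}=w_{ij}^2$ where $x=0$. It need not separate tangent vectors, and we have to control where it fails to do so. For $z\in\hX^\circ$, let $\nu(z)$ be the dimension of the subspace $\{df(z)\mid f\in\Lambda\}$ of $T_z^*\hX$.

\begin{lem}\label{lem:strata}
For every integer $a\ge0$, the set $\{z\in\hX^\circ\mid\nu(z)\le a\}$ has dimension at most $a$.
\end{lem}

\begin{proof}
It suffices to divide $C^\circ$ into finitely many locally closed subsets $\Sigma$ such that $\nu(z)\ge\dim_z\Sigma$ for all $z\in\Sigma$.

We divide the locus $(x=0)$ according to which of the $w_{ij}$ vanish. On such a piece $\Sigma$ we have $I_{ij}=w_{ij}^2$, and the nonvanishing $w_{ij}$ embed $\Sigma$ into a torus. So the $dI_{ij}$ span $T_z^*\Sigma$, and $\nu(z)\ge\dim_z\Sigma$.

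Now suppose that $x\ne0$ at $z$, and lift $z$ to $(x,v)\in\bA^{2N}$. Define $J$, $m$ and $e$ as in Lemma \ref{lem:rank}. They do not depend on the lift, since replacing $v$ by $v+ax$ transforms all $Q_i$ by $\lambda\mapsto\lambda+at$. We divide the locus $(x\ne0)$ according to $J$, to $e$, and to whether $w=(w_{ij})$ is zero.

We first show that $e\ge2$. We may assume that $x_1\ne0$ and $v_1=0$. If every $Q_i$ is a multiple of $Q_1=x_1^2\lambda^2-x_1^{2q-2}t^2$, then for $i\in J$ we get $x_i\ne0$, $v_i=0$ and $x_i^{2q-4}=x_1^{2q-4}$. This means that $z\in B$, a contradiction.

Since $x\ne0$, the differentials $d(x_i^qx_j^q)$ span the same subspace of $T_z^*\hX$ as the $d(x_i^q)$. This subspace is nonzero: if $x_i\ne0$, then $x_i^q$ is a coordinate on the fiber of $\hX^\circ\to X^\circ$ through $z$. If $w\ne0$, it has dimension at least two by Lemma \ref{lem:K}. On the other hand, it maps to zero in $T_{(x,v)}^*\bA^{2N}$. Combining this with Lemma \ref{lem:rank}, we obtain
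\[
\nu(z)\ge(e-1)m-\binom e2+
\begin{cases}2&\text{if }w\ne0,\\1&\text{if }w=0.\end{cases}
\]
There are three cases.

(1) If $w\ne0$ and $e=3$, then $\nu(z)\ge2m-1$. The preimage of $\Sigma$ in $\bA^{2N}$ has dimension at most $2m$, so $\dim\Sigma\le2m-1$.

(2) If $w\ne0$ and $e=2$, then $\nu(z)\ge m+1$. The planes in $E$ form a two-dimensional family, and the condition that $Q_i$ lies in a given plane is a nontrivial equation in $(x_i,v_i)$. So the preimage of $\Sigma$ in $\bA^{2N}$ has dimension at most $m+2$, and $\dim\Sigma\le m+1$.

(3) If $w=0$, then $\nu(z)\ge m$, because $e\in\{2,3\}$ and $m\ge e$. A point of $\Sigma$ is determined by the $x_i$ with $i\in J$, so $\dim\Sigma\le m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
The assumption $r>0$ implies $N\ge2c+2\ge4$, and hence $n\ge5$. Let $V\subset X$ be the zero scheme of general elements $f_1,\dots,f_c\in\Lambda$. Since $\Lambda$ is base point free and $H$ is ample, $V$ has pure dimension $n$ and is contained in $X^\circ$.

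We claim that $V$ is smooth. The function $\nu$ is constant on the fibers of $\hX^\circ\to X^\circ$. By Lemma \ref{lem:strata}, the locus in $X^\circ$ where $\nu=a$ has dimension at most $a-1$. Fix a point of this locus and a lift $z\in\hX^\circ$. The elements of $\Lambda$ have degree two on the fibers of the torsor, and $p\ne2$. So by Euler's identity, $f(z)$ is a nonzero linear function of $df(z)$ for $f\in\Lambda$. Thus the differentials at $z$ of those $f$ with $f(z)=0$ form a space of dimension $a-1$. It follows that the tuples $(f_1,\dots,f_c)$ which vanish at $z$ and have linearly dependent differentials there form a subset of $\Lambda^c$ of codimension
\[
c+\max(0,a-c)\ge a.
\]
Letting the point vary, we see that a general tuple has this property at no point. This proves the claim.

Next we compute the Picard number. \'Etale cohomology and perversity are unchanged under finite universal homeomorphisms. So Lemma \ref{lem:G}(3) shows that $\bQ_\ell[2N-2]$ is a perverse sheaf on $X$ and that $\dim H^2(X,\bQ_\ell)=1$. By Artin's vanishing theorem \cite[\S4.1]{bbd}, a perverse sheaf on an affine variety has no compactly supported cohomology in negative degrees. Hence $H^i_c(U,\bQ_\ell)=0$ for every affine open set $U\subset X$ and all $i<2N-2$. Since $X\setminus V$ is a union of $c$ affine open sets, the Mayer--Vietoris sequence gives $H^i_c(X\setminus V,\bQ_\ell)=0$ for $i\le n$. Therefore
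\[
H^i(X,\bQ_\ell)\cong H^i(V,\bQ_\ell)\qquad\text{for }i<n.
\]
So $V$ is connected and $b_2(V)=1$. In particular, $V$ has Picard number one.

Finally, Theorem \ref{thm:key} and adjunction give $-K_V\sim_\bQ(N+2-q-2c)H|_V$ and $((H|_V)^n)=2^c\,d(N,q)$.
\end{proof}

\section{Degrees above \texorpdfstring{$(n+1)^n$}{that of projective space}}\label{sec4}

It remains to choose the parameters in Theorem \ref{thm:smooth}.

\begin{proof}[Proof of Theorem \ref{mainthm}]
If $p>n/\log n$, the required bound is less than one and we may take $V=\bP^n$. Otherwise, let $q$ be the largest power of $p$ with $q\le n/\log n$. Then $q\ge p$ and $q>n/(p\log n)$. Put
\[
N:=\lfloor 2n/3\rfloor-q,\qquad c:=2N-2-n.
\]
Since $n\ge500$, we have
\[
c\ge\frac{n-10}{3}-\frac{2n}{\log n}\ge1\qquad\text{and}\qquad r=2n-3N+6-q>2q.
\]
So Theorem \ref{thm:smooth} gives a smooth Fano variety $V$ of dimension $n$ and Picard number one. By \eqref{eq:d},
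\[
((-K_V)^n)\ge r^nq^{N-2}\ge2^n\,q^{5n/3-q-3}.
\]
We have $q^q\le\exp(n)<2^{5n/3}$ and $q^3\le n^3\le2^n$. Hence $((-K_V)^n)\ge(q/2)^{5n/3}$, and the theorem follows.
\end{proof}

The above estimates are wasteful when $n$ is small, as the next example shows.

\begin{expl}\label{ex:41}
Take $p=q=7$, $N=22$ and $c=1$. Then $n=41$ and $r=15$. The first five terms of \eqref{eq:d} give
\[
d(22,7)>7^{20}\left(1+\frac{20}{7}+\frac{209}{7^2}+\frac{1518}{7^3}+\frac{8602}{7^4}\right)>16\cdot7^{20}.
\]
So $((-K_V)^{41})>32\cdot7^{20}\cdot15^{41}$. On the other hand, the degree of $\bP^{41}$ is
\[
42^{41}=2.8\cdot(1.12)^{20}\cdot7^{20}\cdot15^{41}<28\cdot7^{20}\cdot15^{41}.
\]
\end{expl}

\begin{expl}\label{ex:index}
Fix $q$, take $c=1$, and let $N$ tend to infinity. Then $n=2N-3$ and $r=\frac{n+3}{2}-q$. By Stirling's formula, the term of \eqref{eq:d} with $j=\lfloor N/(q-1)\rfloor$ equals $\big(\frac{q^2}{q-1}+o(1)\big)^N$. Hence
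\[
\liminf_{N\to\infty}\frac{((-K_V)^n)^{1/n}}{n+1}\ge\frac{q}{2\sqrt{q-1}}.
\]
The right hand side is greater than one for every $q\ge3$, and it tends to infinity with $q$. So for every constant $C$, the bound $(Cn)^n$ fails even among varieties with $-K_V\sim_{\bQ}rH$, where $H$ is Cartier and $r\ge\frac n2-C'$ for a suitable constant $C'=C'(C,p)$.
\end{expl}

\begin{rem}\label{rem:lift}
The examples above are tied to characteristic $p$ in the following sense. By the proof of Lemma \ref{lem:K} and \eqref{eq:seq}, the rational $2$-form $d(x_i^q)\wedge d(x_j^q)/w_{ij}^q$ on $\hX$ does not depend on $i\ne j$, and hence is regular on $\hX^\circ$. Contracting it with the Euler vector field of the torsor $\hX^\circ\to X^\circ$ gives a nonzero section of $\Omega^1_X((2-q)H)$ on $X^\circ$. By case (1) in the proof of Lemma \ref{lem:strata}, $\Lambda$ separates tangent vectors at a general point. So this section restricts to a nonzero section of $\Omega^1_V((2-q)H)$ for general $V$. Thus Akizuki--Nakano vanishing fails on $V$ in total degree one, and $V$ does not lift to $W_2(k)$ by \cite[Corollaire 2.8]{di87}. The construction also uses $p\ne2$ in an essential way, through the square roots in Lemma \ref{lem:theta}. We do not know whether \eqref{conj} holds in characteristic zero or two, or whether the exponent $5/3$ can be improved.
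\end{rem}

\end{document}
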